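# Sharp mixed-norm estimates for the X-ray and k-plane transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kakeya maximal estimates, with their usual δ^{-ε} loss, imply Christ's 1984 conjecture on the k-plane transform for all d and k, with no loss. For k ≥ 2 they also imply the endpoint inequality
$$\int_{G(d,k)}\sup_x \mathcal H^k\big(E\cap(x+V)\big)^d\,dV\le C_d|E|^k .$$
Combined with the recently announced proof of the local smoothing conjecture, this determines all global and local L^p → L^q(L^r) bounds for the X-ray and k-plane transforms. Using only published results, we also prove the Ellenberg–Oberlin–Tao k-plane maximal conjecture over finite fields, and the X-ray conjecture for p < (4d+3)/7 when d ≥ 6.

## 1. Introduction

Let $1\le k<d$, and let $dV$ be the invariant probability measure on the Grassmannian $G(d,k)$. For $y\in V^\perp$ put
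$$T_kf(V,y)=\int_{y+V}f,\qquad \|F\|_{L^q(L^r)}=\Big(\int_{G(d,k)}\|F(V,\cdot)\|_{L^r(V^\perp)}^q\,dV\Big)^{1/q}.$$
The inequality
$$\|T_kf\|_{L^q(L^r)}\le C\|f\|_{L^p(\mathbb R^d)}\tag{1}$$
can hold only if
$$1\le p<\frac dk,\qquad \frac dp-\frac{d-k}{r}=k,\qquad q\le(d-k)p'.\tag{2}$$
*Christ's conjecture* [C] is that these conditions are sufficient. R. Oberlin [O2] states the corresponding local conjectures, for functions supported in a ball.

Write $\mathrm{Kak}(n)$ for the Kakeya maximal estimate in $\mathbb R^n$:
$$\|f^*_\delta\|_{L^n(S^{n-1})}\le C_\varepsilon\delta^{-\varepsilon}\|f\|_{L^n(\mathbb R^n)}\qquad(\varepsilon>0,\ 0<\delta<1).$$
Here $f^*_\delta(\theta)$ is the supremum of the averages of $|f|$ over tubes of length 1, radius $\delta$ and direction $\theta$.

### Previous results

Following Drury [D1, D2], Christ [C] proved the conjecture for $p\le(d+1)/(k+1)$ and for $p\le2$. This settles it for $k\ge d/2$. The endpoint bound $L^{d/k,1}\to L^d(L^\infty)$ is due to D. Oberlin and Stein [OS] for $k=d-1\ge2$, and to Drury [D3] for $k>d/2$.

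For $k=1$, Wolff [W] and Łaba–Tao [LT] went beyond $p=(d+1)/2$ with a loss of derivatives. For $d\ge6$, R. Oberlin [O2] proved the local estimate at
$$(p,q,r)=\Big(\frac{4d+3}7,\ \frac{4d+3}4-\varepsilon,\ \frac{4d+3}3-\varepsilon\Big).\tag{3}$$

$\mathrm{Kak}(2)$ is Córdoba's theorem [Co]. After Wang and Zahl's solution of the Kakeya set conjecture in $\mathbb R^3$ [WZ], OpenAI released proofs of $\mathrm{Kak}(3)$ [OA1] and of the local smoothing conjecture in every dimension [OA2]; see [XW] for an exposition. Local smoothing implies $\mathrm{Kak}(n)$ for all $n$ by known implications (see [T]).

Given these estimates, existing methods yield local X-ray bounds with an $\varepsilon$ loss in the exponents. The iteration of Bourgain [B] and Oberlin [O1] then shows that, for $k\geq2$, a set containing a translate of every $k$-plane has positive measure. Two obstacles to Christ's conjecture remain.

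* **The exponent $q$.** At $r=\infty$ the iteration gives $q=d-k+1$ instead of $q=d$. The loss in $q$ is pointed out in [O2]. It also occurs over finite fields, where Ellenberg, Oberlin and Tao proved the Kakeya maximal estimate but left the $k$-plane estimate open [EOT, Conjecture 4.13].
* **The $\varepsilon$ loss.** For $q=(d-k)p'$, inequality (1) is invariant under the whole affine group, and every convex body is extremal up to a constant. No loss in scale or eccentricity can be absorbed.

We overcome both.

### New results

**Theorem 1.** *Let $1\le k<d$, and assume $\mathrm{Kak}(n)$ for $d-k+1\le n\le d$.*

*(a) Inequality (1) holds for all exponents satisfying (2).*

*(b) If $k\ge2$, then for all Borel functions $f$,*
$$\Big(\int_{G(d,k)}\Big(\sup_x\int_{x+V}|f|\Big)^d dV\Big)^{1/d}\le C_d\|f\|_{L^{d/k,1}(\mathbb R^d)}.$$

*Conversely, the conclusion of (a) for $k=1$ implies $\mathrm{Kak}(d)$.*

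Thus in each dimension the X-ray conjecture and the Kakeya maximal conjecture are equivalent. Part (b) is the sharp quantitative form of the $(d,k)$ Besicovitch problem. If $E$ meets some translate of each $V\in\Omega$ in $k$-dimensional measure at least $\lambda$, then $|E|\gtrsim\lambda^{d/k}|\Omega|^{1/k}$.

We also obtain both local conjectures of [O2].

**Corollary 2.** *Under the same hypothesis, let $1\le p,q,r\le\infty$. Then (1) holds for all $f$ supported in the unit ball if and only if*
$$k+\frac{d-k}r\ge\frac dp,\qquad \frac kq+\frac1r\ge\frac1p,$$
*with two exceptions where it fails: $r=\infty$, $p=d/k$; and $r=\infty$, $k=1$, $p<\infty$.*

By [OA2], the hypothesis holds for all $d$ and $k$. For the X-ray transform in $\mathbb R^3$, [OA1] suffices. These are recent preprints whose proofs we have not verified, so we keep the hypothesis explicit. The next two theorems do not depend on them.

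**Theorem 3 (ε-removal).** *Let $k=1$ and $(d+1)/2<p_0<d$, and put $q_0=(d-1)p_0'$ and $r_0=(d-1)p_0/(d-p_0)$. Suppose that (1) holds for functions supported in the unit ball, for triples arbitrarily close to $(p_0,q_0,r_0)$. Then (1) holds on $\mathbb R^d$ whenever (2) holds and $p<p_0$.*

*In particular, by (3), the X-ray conjecture holds for $d\ge6$ and $p<(4d+3)/7$.*

**Theorem 4.** *Let $\mathbb F$ be a finite field and $1\le k<d$. For $f:\mathbb F^d\to\mathbb C$,*
$$\Big(\mathbb E_V\Big(\max_x\sum_{y\in x+V}|f(y)|\Big)^d\Big)^{1/d}\le C_d\Big(\sum_y|f(y)|^{d/k}\Big)^{k/d},$$
*where $\mathbb E_V$ is the average over $k$-dimensional subspaces.*

Interpolation with the trivial $\ell^1\to L^\infty$ bound gives the full range $p\le d/k$, $q\le(d-k)p'$. This proves the conjecture of Ellenberg, Oberlin and Tao.

### Method

To reach $q=d$, we apply the Kakeya estimate in the quotients $\mathbb R^d/W$, with $\dim W=k-1$, to three different functions. One of them is a $k$-linear expression in $f$. Hölder's inequality combines the three bounds with exactly the right exponents (§3).

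To remove the loss, we show that the local estimates gain a power when the set has small intersection with every ellipsoid of unit volume (§§4–5). We then split an arbitrary set into clusters of ellipsoids, in such a way that the gain outweighs the loss (§6).

The use of the Blaschke–Petkantschin formula in this subject goes back to Drury and Christ. Lemma 8 is a form of Bourgain's smoothing argument [B]. We also use Lewis's position [L], ball growing in graphs [A], and a greedy decomposition of the kind familiar from refined Strichartz estimates.

## 2. Preliminaries

All sets are Borel. Implicit constants may depend on $d$, on the exponents, and on $\varepsilon$ when it appears. An estimate containing $\varepsilon$ is asserted for all small $\varepsilon>0$. The positive exponents $b,c,c_0,c_1$ never depend on $\varepsilon$.

We identify $(V,y)$ with the affine plane $y+V$, and give the space of affine planes the measure $dy\,dV$.

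**The critical exponents.** For $\gamma\ge0$ set
$$p_\gamma=\frac{d+\gamma}{k+\gamma},\qquad q_\gamma=d+\gamma,\qquad r_\gamma=\frac{d+\gamma}{\gamma}.$$
The values $\gamma>0$ give exactly the triples in (2) with $p>1$ and $q=(d-k)p'$. The value $\gamma=0$ is the endpoint. Write
$$\|F\|_{[\gamma]}=\|F\|_{L^{q_\gamma}(L^{r_\gamma})},\qquad \mathcal N_\gamma(F)=\|F\|_{[\gamma]}^{d+\gamma}.$$
For $\gamma>0$ we have $\mathcal N_\gamma(F)=\int(\int|F|^{1+d/\gamma}dy)^\gamma dV$. By Hölder's inequality,
$$\gamma\mapsto\mathcal N_\gamma(F)\text{ is log-convex},\qquad \mathcal N_\gamma(F)\le\mathcal N_0(F)\sup_V\|F(V,\cdot)\|_1^\gamma.\tag{4}$$
Christ's theorem covers $\gamma\ge1$. In particular,
$$\mathcal N_1(T_j1_E)\lesssim|E|^{j+1}\qquad(1\le j<d).\tag{5}$$

**Affine invariance.** Let $A$ be a volume-preserving affine map with linear part $A_0$. Let $J(V)$ be the Jacobian of $A_0|_V$. For a plane $P$ parallel to $V$, put $F^A(P)=J(V)^{-1}F(AP)$. Then $T_k(f\circ A)=(T_kf)^A$.

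The induced map $\mathbb R^d/V\to\mathbb R^d/A_0V$ has Jacobian $J(V)^{-1}$. The map $V\mapsto A_0V$ has Jacobian $J(V)^{-d}$ [FT]. Since $q_\gamma-q_\gamma/r_\gamma=d$, it follows that
$$\|F^A\|_{[\gamma]}=\|F\|_{[\gamma]}.\tag{6}$$
Replacing $f$ by $f(\cdot/R)$ multiplies $\|T_kf\|_{[\gamma]}$ by $R^{d/p_\gamma}$.

**The Blaschke–Petkantschin formula** [SW, Theorem 7.2.7]. Let $1\le j<m$, and let $\Delta$ be the $j$-volume of the simplex with vertices $x_0,\dots,x_j$. For $\Phi\ge0$,
$$\int_{(\mathbb R^m)^{j+1}}\Phi=c_{m,j}\int\Big(\int_{Q^{j+1}}\Phi\,\Delta^{m-j}\Big)dQ,\tag{7}$$
where $Q$ ranges over the affine $j$-planes of $\mathbb R^m$.

**The form of the Kakeya estimate that we use.** Let $0<\delta\le2R$. Suppose $u,\tilde u\ge0$ are continuous on $\mathbb R^n$, that $u$ is supported in $B(0,3R)$, and that $u(x)\le\tilde u(x+z)$ whenever $|z|\le\delta$. Each line integral of $u$ is then at most $CR$ times the average of $\tilde u$ on a parallel tube of length $6R$ and radius $\delta$. After rescaling, $\mathrm{Kak}(n)$ gives
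$$\int_{G(n,1)}\Big(\sup_x\int_{x+\ell}u\Big)^nd\ell\lesssim(R/\delta)^\varepsilon\int\tilde u^{\,n}.\tag{8}$$

We apply this in quotients. Let $k\ge2$ and $n=d-k+1$, and let $u\ge0$ be a function on affine $(k-1)$-planes. For subspaces $W\subset V$ of dimensions $k-1$ and $k$, put
$$u^\sharp(W,V)=\sup_{P\parallel V}\int_{Q\subset P,\ Q\parallel W}u(Q).$$
The planes $Q$ in this integral form a line in $W^\perp\cong\mathbb R^n$, and we integrate with respect to length. If $u(W,\cdot)$ and $\tilde u(W,\cdot)$ satisfy the hypotheses of (8), then
$$\int_{V\supset W}u^\sharp(W,V)^n\,dV\lesssim(R/\delta)^\varepsilon\int_{W^\perp}\tilde u(W,y)^n\,dy.\tag{9}$$
Integrals over $V\supset W$ and over $W\subset V$ use invariant probability measures. Thus $\int_V\int_{W\subset V}=\int_W\int_{V\supset W}$.

**Notation for sets.** Define
$$\eta(E)=\sup\{|E\cap K|:\ K\text{ an ellipsoid of volume }1\}.$$
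Call $(E,R)$ *admissible* if $R\ge1$, $E\subset B(0,R)$ and $0<|E|\le1$. In that case $0<\eta(E)\le1$.

Let $\varphi_\delta$ be the $L^1$-normalized indicator of $B(0,\delta)$, and put $f_\delta=1_E*\varphi_\delta$. This function is continuous, with $0\le f_\delta\le1$ and $\int f_\delta=|E|$. Moreover,
$$f_\delta(x)\le2^df_{2\delta}(x+z)\quad(|z|\le\delta),\qquad\|T_jf_\delta\|_{[\gamma]}\le\|T_j1_E\|_{[\gamma]}.\tag{10}$$
By (8), $\mathrm{Kak}(d)$ implies that for admissible $(E,R)$,
$$\mathcal N_0(T_1f_\delta)\lesssim(R/\delta)^\varepsilon\qquad(0<\delta\le2R).\tag{11}$$

## 3. From (k−1)-planes to k-planes with the sharp exponent

**Proposition 5.** *Let $2\le k<d$ and $n=d-k+1$, and assume $\mathrm{Kak}(n)$. Put*
$$\beta=\frac kd\cdot\frac{n-1}n,\qquad\tau=\frac{d-k}d\cdot\frac{n-1}n.$$
*For admissible $(E,R)$ and $0<\delta\le R$,*
$$\mathcal N_0(T_kf_\delta)\lesssim(R/\delta)^\varepsilon\,\mathcal N_0(T_{k-1}f_\delta)^\beta\,\mathcal N_1(T_{k-1}f_{2\delta})^\tau.$$

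*Proof.* Write $f=f_\delta$. For affine $(k-1)$-planes $Q$ and $W\in G(d,k-1)$, define
$$\rho(Q)=\int_Qf,\qquad g(Q)=\int_{Q^k}\Delta^n\prod_{i=0}^{k-1}f(x_i),\qquad a(W)=\sup_{Q\parallel W}\rho(Q).$$
For $V\in G(d,k)$ put $\alpha(V)=\int_{W\subset V}a(W)^k\,dW$ and
$$F_1(V)=\int_{W\subset V}\big((g^{1/n})^\sharp\big)^n\,dW,$$
$$F_2(V)=\int_{W\subset V}a(W)^d\big((\rho^{1/n})^\sharp\big)^n\,dW,$$
$$F_3(V)=\int_{W\subset V}\big((\rho^{(d+1)/n})^\sharp\big)^n\,dW.$$

Fix a plane $P\parallel V$, and let $m=\int_Pf$. Apply (7) inside $P$, and then Hölder's inequality on $Q^k$:
$$m^k=C\int_{Q\subset P}\int_{Q^k}\Delta\prod_if(x_i)\le C\int_{Q\subset P}g(Q)^{1/n}\rho(Q)^{k(n-1)/n}.$$
Bound $\rho(Q)$ by $a(W)$, where $W$ is the direction of $Q$. Hölder's inequality in $W$ gives
$$m^{kn}\lesssim F_1(V)\,\alpha(V)^{n-1}.\tag{12}$$

Next, for each $W\subset V$ we have $m=\int_{Q\subset P,\,Q\parallel W}\rho(Q)$. Since
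$$\frac kd\cdot\frac1n+\frac{d-k}d\cdot\frac{d+1}n=1,$$
Hölder's inequality gives
$$m\le\big((\rho^{1/n})^\sharp\big)^{k/d}\big((\rho^{(d+1)/n})^\sharp\big)^{(d-k)/d}.$$
Raise this to the power $n$, multiply by $a(W)^k$, and integrate over $W\subset V$. Another application of Hölder's inequality yields
$$m^n\alpha(V)\le F_2(V)^{k/d}F_3(V)^{(d-k)/d}.\tag{13}$$

Multiply (12) by $m^{n(n-1)}$ and use (13) to eliminate $\alpha(V)$. Since $k+n-1=d$, we obtain
$$\sup_{P\parallel V}\Big(\int_Pf\Big)^d\lesssim F_1(V)^{1/n}F_2(V)^\beta F_3(V)^\tau.\tag{14}$$
The three exponents on the right sum to 1.

Define $\tilde\rho$ and $\tilde g$ in the same way as $\rho$ and $g$, using $\tilde f=2^df_{2\delta}$. By (10), $\rho(Q)\le\tilde\rho(Q+z)$ and $g(Q)\le\tilde g(Q+z)$ for $|z|\le\delta$. So (9) gives
$$\int F_1\lesssim(R/\delta)^\varepsilon\int\tilde g(Q)\,dQ=C(R/\delta)^\varepsilon\|\tilde f\|_1^k,$$
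$$\int F_2\lesssim(R/\delta)^\varepsilon\|\tilde f\|_1\int a(W)^d\,dW,$$
$$\int F_3\lesssim(R/\delta)^\varepsilon\int\tilde\rho(Q)^{d+1}\,dQ.$$
The equality in the first line is (7) in $\mathbb R^d$. We have $\|\tilde f\|_1\le2^d$, $\int a^d=\mathcal N_0(T_{k-1}f)$ and $\int\tilde\rho^{\,d+1}=\mathcal N_1(T_{k-1}\tilde f)$. Integrating (14) and applying Hölder's inequality finishes the proof. ∎

## 4. Near-extremal sets concentrate on ellipsoids

This section uses no Kakeya hypothesis.

**Proposition 6.** *There is $c>0$ such that $\mathcal N_2(T_11_E)\lesssim\eta(E)^c$ for all bounded $E$ with $|E|\le1$.*

*Proof.* Assume $|E|>0$ and write $\eta=\eta(E)$. For $v\ne0$ and $0<t\le1$ put
$$\psi(x,v)=\int_{\mathbb R}1_E(x+sv)\,ds,\qquad E_v=\{x\in E:\psi(x,v)\ge1\},\qquad S_t=\{v:|E_v|\ge t\}.$$
The function $\psi$ is homogeneous of degree $-1$ in $v$. Hence $S_t$ is bounded and star-shaped. Let $\lambda_t(\theta)$ be its radial function. For a unit vector $\theta$ and $a>0$, Fubini's theorem gives
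$$\int_{\theta^\perp}(T_11_E)^{1+a}dy=\int_E\psi(x,\theta)^a\,dx=\int_0^\infty ar^{a-1}|E_{r\theta}|\,dr=\int_0^1\lambda_t(\theta)^a\,dt.$$
Taking $a=d$ and using (5), we get $\int_0^1|S_t|\,dt\lesssim1$. By monotonicity, $|S_t|\lesssim t^{-1}$. Taking $a=d/2$ and using Minkowski's inequality, we get
$$\mathcal N_2(T_11_E)^{1/2}\lesssim\int_0^1|S_t|^{1/2}\,dt.$$
It therefore suffices to prove
$$|S_t|\lesssim t^{-C}\eta^{c_0}.\tag{15}$$
Indeed, a suitable geometric mean of the two bounds then gives $|S_t|\lesssim t^{-3/2}\eta^c$.

Fix $t$, write $S=S_t$, and assume $|S|>0$. Put $\kappa=1/(d-1)$.

*Step 1: a large subset of $S$ has small determinants.* Let $v_1,\dots,v_d$ be independent, and put $D=|\det(v_1,\dots,v_d)|$ and $F=\bigcap_iE_{v_i}$. In the coordinates given by this basis, $E$ has measure at most $1/D$. Every line parallel to a coordinate axis that meets $F$ meets $E$ in length at least 1. So each coordinate projection of $F$ has measure at most $1/D$.

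The Loomis–Whitney inequality gives $(|F|/D)^{d-1}\le D^{-d}$, that is, $D^\kappa|F|\le1$.

Let $U_x=\{v\in S:x\in E_v\}$. Integrating the last inequality over $S^d$, and using the definition of $S$, we obtain
$$\int_E\int_{U_x^d}|\det(v_1,\dots,v_d)|^\kappa\,dv\,dx\le|S|^d,\qquad\int_E|U_x|\,dx\ge t|S|.$$
The points $x\in E$ with $|U_x|\ge t|S|/2$ form a set of measure at least $t/2$. For one of them, $U=U_x$ satisfies
$$|U|\ge\frac{t|S|}2,\qquad\frac1{|U|^d}\int_{U^d}|\det(v_1,\dots,v_d)|^\kappa\,dv\le(2/t)^{d+1}.\tag{16}$$

*Step 2: normalization.* The function $A\mapsto|U|^{-1}\int_U|Av|^\kappa dv$ is continuous and homogeneous of degree $\kappa$, and it is positive on nonzero matrices. So it attains a minimum $w$ on $SL_d(\mathbb R)$, say at $A$.

Let $\nu$ be the law of $\theta=Av/|Av|$ under the probability measure $|Av|^\kappa dv/(w|U|)$ on $U$. Differentiating along $e^{sH}A$, with $\operatorname{tr}H=0$, gives $\int\langle H\theta,\theta\rangle\,d\nu=0$. Hence $\int\theta\theta^{T}d\nu=I/d$. Expanding the determinant, we find
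$$\int\det(\theta_1,\dots,\theta_d)^2\,d\nu^{\otimes d}=d!/d^d.$$
For unit vectors, $|\det|^\kappa\ge|\det|^2$. The average in (16) is therefore at least $w^dd!/d^d$, and so $w\lesssim t^{-2}$.

By Markov's inequality, half of $AU$ lies in $B(0,L)$ with $L=Ct^{-2(d-1)}$. Replacing $E$ by $AE$ replaces $S$ by $AS$, and changes neither $|S|$ nor $\eta$. We may thus assume that $|S\cap B(0,L)|\ge t|S|/4$.

*Step 3: an energy bound.* Using polar coordinates,
$$\frac{t^2|S|}4\le\int_{|v|\le L}|E_v|\,dv\le\int_E\int_{|v|\le L}\psi(x,v)\,dv\,dx=CL^{d-1}\int_E\int_E\frac{dy\,dx}{|x-y|^{d-1}}.$$
For $r\ge1$ we have $|E\cap B(x,r)|\lesssim r^d\eta$. Also $\int_Y|x-y|^{1-d}dy\lesssim|Y|^{1/d}$ for every set $Y$. The inner integral is therefore $\lesssim r\eta^{1/d}+r^{1-d}$. Taking $r=\eta^{-1/d^2}$ proves (15) with $c_0=(d-1)/d^2$. ∎

**Corollary 7.** *Under the hypothesis of Theorem 1, with $k\ge2$, there is $c>0$ such that*
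$$\|T_kf_\delta\|_{[0]}\lesssim(R/\delta)^\varepsilon\eta(E)^c$$
*for admissible $(E,R)$ and $0<\delta\le R$.*

*Proof.* By (4), (10), (11) and Proposition 6,
$$\mathcal N_1(T_1f_{2\delta})^2\le\mathcal N_0(T_1f_{2\delta})\,\mathcal N_2(T_11_E)\lesssim(R/\delta)^\varepsilon\eta(E)^c.$$
Proposition 5 and (11) now give the case $k=2$.

For $k\ge3$, induct on $k$ using Proposition 5. The factor $\mathcal N_0(T_{k-1}f_\delta)^\beta$ supplies a positive power of $\eta(E)$. The factor $\mathcal N_1(T_{k-1}f_{2\delta})$ is bounded, by (5) and (10). ∎

## 5. Removing the mollifier

**Lemma 8.** *Suppose either that $k=1$ and $0<\gamma\le1$, or that $k\ge2$, $\gamma=0$ and $\mathrm{Kak}(d-k+1)$ holds. Then there is $b>0$ such that*
$$\|T_k(1_E-f_\delta)\|_{[\gamma]}\lesssim R^d(\delta/R)^b$$
*for admissible $(E,R)$ and $0<\delta\le R$.*

*Proof.* By scaling, it suffices to prove the bound $C\delta^b$ for all $E\subset B(0,1)$ and $\delta\le1$.

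For $0<s\le1$ let $D_s=f_{s/2}-f_s$. This function is bounded by 1, is supported in $B(0,2)$, and has Lipschitz constant $O(1/s)$. In particular, $|T_jD_s|\lesssim1$. Also $|\widehat{D_s}(\xi)|^2\lesssim s|\xi|\,|\widehat{1_E}(\xi)|^2$. For $1\le j<d$, the Fourier slice theorem gives
$$\int|T_jD_s|^2=C\int|\widehat{D_s}(\xi)|^2|\xi|^{-j}d\xi\lesssim s\int|\widehat{1_E}(\xi)|^2|\xi|^{1-j}d\xi\lesssim s.\tag{17}$$
The last step uses the $L^\infty$ bound for $\widehat{1_E}$ on $|\xi|\le1$, and Plancherel's theorem elsewhere.

If $k=1$, then $r_\gamma\ge2$. So (17) and Jensen's inequality give $\mathcal N_\gamma(T_1D_s)\lesssim s^\gamma$.

If $k\ge2$, put $n=d-k+1\ge2$ and $\tilde u=|T_{k-1}D_s|$. Translating a plane by at most $s^2$ changes $\tilde u$ by at most $Cs$. Hence (9) applies to $u=(\tilde u-Cs)_+$ at scale $s^2$. For every $W\subset V$,
$$\|T_kD_s(V,\cdot)\|_\infty\le u^\sharp(W,V)+C's.$$
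By (9) and (17),
$$\int\|T_kD_s(V,\cdot)\|_\infty^n\,dV\lesssim s^{-2\varepsilon}\int\tilde u^{\,n}+s^n\lesssim s^{1/2}.$$
Since $n\le d$ and $T_kD_s$ is bounded, $\mathcal N_0(T_kD_s)\lesssim s^{1/2}$.

In both cases, $\|T_kD_s\|_{[\gamma]}\lesssim s^b$ for some $b>0$. Finally, $1_E-f_\delta=\sum_{i\ge0}D_{2^{-i}\delta}$ in $L^1(\mathbb R^d)$. So for each $V$ we have $|T_k(1_E-f_\delta)|\le\sum_i|T_kD_{2^{-i}\delta}|$ almost everywhere on $V^\perp$. Summing the geometric series proves the lemma. ∎

Say that $T_k$ has property $\mathrm G(\gamma)$ if there is $c>0$ such that, for all $\varepsilon>0$ and all admissible $(E,R)$,
$$\|T_k1_E\|_{[\gamma]}\lesssim R^\varepsilon\eta(E)^c.$$

**Proposition 9.**

*(i) Under the hypothesis of Theorem 1, with $k\ge2$, the operator $T_k$ has $\mathrm G(0)$.*

*(ii) Let $0<\gamma_0<1$. Suppose that*
$$\|T_11_E\|_{[\gamma_0]}\lesssim R^\varepsilon\quad\text{for all admissible }(E,R).\tag{18}$$
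*Then $T_1$ has $\mathrm G(\gamma)$ for $\gamma_0<\gamma\le1$.*

*(iii) $\mathrm{Kak}(d)$ implies (18) for every $0<\gamma_0<1$.*

*Proof.* (i) Put $\eta=\eta(E)$, and choose $\delta$ so that $R^d(\delta/R)^b=\eta$. Corollary 7 and Lemma 8 give
$$\|T_k1_E\|_{[0]}\lesssim(R^d/\eta)^{\varepsilon/b}\eta^c+\eta.$$
We may assume $c\le1$. For $\varepsilon\le bc/2$, the right side is at most $2R^{d\varepsilon/b}\eta^{c/2}$.

(ii) Use the log-convexity in (4) between $\gamma_0$ and 2, together with Proposition 6.

(iii) By (4) and (11), $\mathcal N_{\gamma_0}(T_1f_\delta)\lesssim(R/\delta)^\varepsilon$. Now apply Lemma 8, with $\delta$ chosen so that $R^d(\delta/R)^b=1$. ∎

## 6. Removing the loss

For ellipsoids $K,K'$ of volume 1, let $\Lambda(K,K')$ be the least $\lambda\ge1$ such that $K\subset\lambda K'$ and $K'\subset\lambda K$. Each ellipsoid is dilated about its own centre.

If $K\subset\lambda K'$ and $\mu\ge1$, then $\mu K\subset\mu\lambda K'$. To see this, centre $K'$ at 0 and let $z$ be the centre of $K$. For $z\pm v\in K$, apply the triangle inequality for the norm of $K'$ to
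$$z+\mu v=\tfrac{\mu+1}2(z+v)-\tfrac{\mu-1}2(z-v).$$
It follows that $\Lambda(K,K'')\le\Lambda(K,K')\Lambda(K',K'')$.

**Lemma 10.** *There is $c_1>0$ such that, for $0\le\gamma\le1$,*
$$\|\min(T_k1_K,T_k1_{K'})\|_{[\gamma]}\lesssim\Lambda(K,K')^{-c_1}.$$

*Proof.* Call the minimum $H$. By (4), it suffices to treat $\gamma=0$. By (6), we may assume that $K$ is a ball centred at 0 and that $K'=z+AK$, where
$$A=\operatorname{diag}(a_1,\dots,a_d),\qquad a_1\ge\dots\ge a_d>0,\qquad\det A=1.$$
Then $H\lesssim1$. Put $D=\max(a_1,|z|)$. Since $a_d\ge a_1^{1-d}$, we have $\Lambda(K,K')\lesssim D^d$. So it suffices to bound $\mathcal N_0(H)$ by a negative power of $D$.

Suppose first that $a_1<D^{1/2}$, so that $|z|=D$. If a plane parallel to $V$ meets both ellipsoids, then $\operatorname{dist}(z/|z|,V)\lesssim D^{-1/2}$. Such $V$ form a set of measure $O(D^{-1/2})$. Hence $\mathcal N_0(H)\lesssim D^{-1/2}$.

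Now suppose that $a_1\ge D^{1/2}$. Let $\mu(V)$ be the Jacobian of the projection of $V$ onto the last $k$ coordinates. The Jacobian of $A^{-1}|_V$ is at least $\mu(V)/(a_{d-k+1}\cdots a_d)$. Among parallel sections of an ellipsoid the central one is largest, so
$$T_k1_{K'}(V,y)\lesssim\frac{a_{d-k+1}\cdots a_d}{\mu(V)}\le\frac{a_1^{-k/(d-1)}}{\mu(V)}\le\frac{D^{-1/(2d)}}{\mu(V)}.$$
Since $H^d\lesssim H^{1/2}$, we get $\mathcal N_0(H)\lesssim D^{-1/(4d)}\int\mu(V)^{-1/2}dV$.

This integral is finite. Realize $V$ as the span of $k$ independent standard Gaussian vectors. The volume of their parallelepiped is independent of $V$. Its product with $\mu(V)$ is the absolute determinant of a $k\times k$ Gaussian matrix. That determinant is distributed as a product of independent variables $\chi_1,\dots,\chi_k$, and so has a finite moment of order $-1/2$. ∎

**Proposition 11.** *Let $0\le\gamma\le1$ and $k+\gamma>1$. If $T_k$ has $\mathrm G(\gamma)$, then for every set $E$ of finite measure,*
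$$\|T_k1_E\|_{[\gamma]}\lesssim|E|^{1/p_\gamma}.\tag{19}$$

*Proof.* Drop the subscripts $k$ and $\gamma$. The hypotheses give $q\le r$ and $\sigma:=1/p-1/q>0$. We may decrease the exponent $c$ in $\mathrm G(\gamma)$ so that $c\le\sigma/2$.

*Step 1: one cluster.* Let $F\subset\lambda K$, where $K$ is an ellipsoid of volume 1, $\lambda\ge1$ and $0<|F|\le1$. An affine map takes $F$ to a set $F'$ with
$$|F'|=1,\qquad F'\subset B(0,C\lambda|F|^{-1/d}),\qquad\eta(F')\le\eta(F)/|F|.$$
By (6) and scaling, $\|T1_F\|=|F|^{1/p}\|T1_{F'}\|$. So for $\varepsilon\le\sigma/2$,
$$\|T1_F\|\lesssim\lambda^\varepsilon\eta(F)^c|F|^{1/p-c-\varepsilon/d}\le\lambda^\varepsilon\eta(F)^c|F|^{1/q}.\tag{20}$$

*Step 2: finitely many ellipsoids.* Suppose that $F$ is covered by ellipsoids $K_1,\dots,K_N$ of volume 1, that $|F|\le1$, and that $\eta(F)\le2/N$. We claim that
$$\|T1_F\|\lesssim N^{-c/4}.\tag{21}$$

Partition $F$ into sets $F_i\subset K_i$. For a set $I$ of indices, write $F_I=\bigcup_{i\in I}F_i$. Put $C_0=3/c_1$ and $s=\lceil4/c\rceil$. Form a graph on $\{1,\dots,N\}$ by joining $i$ and $j$ when $\Lambda(K_i,K_j)\le N^{C_0}$.

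We assign the vertices to clusters in rounds. At the start of a round, all unassigned vertices are available. Pick an available vertex $i$, and let $B_t$ be the ball of radius $t$ about $i$ in the graph induced on the available vertices. Since $\#B_s\le N$, there is $0\le t<s$ with
$$\#B_{t+1}\le N^{1/s}\,\#B_t.$$
Declare $B_t$ a cluster, and make all of $B_{t+1}$ unavailable for the rest of the round. Repeat until no vertex is available.

This construction has three properties.

* No edge joins two different clusters of the same round.
* If $I$ is a cluster with centre $i$, then $F_I\subset N^{C_0s}K_i$.
* Each round assigns at least a fraction $N^{-1/s}$ of the unassigned vertices. Hence there are at most $1+N^{1/s}\log N$ rounds.

Fix a round, and let $\mathcal I$ be the union of its clusters. Given a plane $P$, choose $i\in\mathcal I$ maximizing $T1_{K_i}(P)$. For $j\in\mathcal I$ outside the cluster of $i$, we have
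$$T1_{F_j}(P)\le T1_{K_j}(P)=\min(T1_{K_i},T1_{K_j})(P).$$
Consequently,
$$T1_{F_{\mathcal I}}\le\max_IT1_{F_I}+\sum_{i,j:\ \Lambda(K_i,K_j)>N^{C_0}}\min(T1_{K_i},T1_{K_j}),$$
where $I$ runs over the clusters of the round.

By Lemma 10, the sum has norm $\lesssim N^2N^{-3}$. Since $q\le r$, (20) gives
$$\big\|\max_IT1_{F_I}\big\|\le\Big(\sum_I\|T1_{F_I}\|^q\Big)^{1/q}\lesssim N^{C_0s\varepsilon-c}\Big(\sum_I|F_I|\Big)^{1/q}\le N^{C_0s\varepsilon-c}.$$
Fix $\varepsilon\le\sigma/2$ with $C_0s\varepsilon\le c/4$. Each round then contributes $O(N^{-3c/4})$. There are at most $1+N^{c/4}\log N$ rounds, which proves (21).

*Step 3: an arbitrary set.* By scaling, assume $|E|=1$. Put $E_1=E$. Given $E_i$, choose an ellipsoid $K_i$ of volume 1 with $|E_i\cap K_i|\ge\eta(E_i)/2$, and put $E_{i+1}=E_i\setminus K_i$.

The sets $E_i\cap K_i$ are disjoint and $\eta(E_i)$ is nonincreasing. Therefore $\eta(E_i)\le2/i$. In particular, $\bigcap_iE_i$ is null.

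Up to a null set, $E$ is thus the union of the sets $E_{2^m}\setminus E_{2^{m+1}}$ for $m\ge0$. The $m$-th set satisfies the hypotheses of Step 2 with $N=2^m$. Hence
$$\|T1_E\|\lesssim\sum_{m\ge0}2^{-cm/4}\lesssim1.\qquad∎$$

## 7. Proofs of the Euclidean theorems

**From sets to functions.** Suppose that (19) holds at $\gamma'$ and $\gamma''$, where $0<\gamma'<\gamma<\gamma''\le1$. At each of these two values, $T_k$ maps $L^{p,1}$ to $L^q(L^r)$, because the target is a Banach space. Here we identify the spaces $V^\perp$ measurably with $\mathbb R^{d-k}$.

The reciprocals of the three exponents are affine functions of $1/(d+\gamma)$. Write $(p,q,r)=(p_\gamma,q_\gamma,r_\gamma)$, and let $\theta$ be the corresponding interpolation parameter. The Lions–Peetre formula [Tr, §1.18.4] states that
$$\big(L^{q_{\gamma'}}(X),L^{q_{\gamma''}}(Y)\big)_{\theta,q}=L^q\big((X,Y)_{\theta,q}\big).$$
It shows that $T_k$ maps $L^{p,q}$ to $L^q(L^{r,q})$. Since $p\le q\le r$, we have $L^p\subset L^{p,q}$ and $L^{r,q}\subset L^r$. So (1) holds at $\gamma$. Smaller values of $q$ follow from Hölder's inequality.

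**Proof of Theorem 1.** For $k=1$, Propositions 9 and 11 give (19) for $0<\gamma\le1$. For $k\ge2$, they give (19) at $\gamma=0$, and (4) extends it to $0<\gamma\le1$. The preceding paragraph then proves (a) for $0<\gamma<1$. The remaining exponents are covered by Christ's theorem.

For (b), let $U$ be open. Then $T_k1_U(V,\cdot)$ is lower semicontinuous, so its supremum equals its essential supremum. Thus (19) at $\gamma=0$ is exactly (b) for $1_U$.

For general $f$, take open sets $U_j\supset\{|f|>2^j\}$ for $j\in\mathbb Z$. Then $|f|\le\sum_j2^{j+1}1_{U_j}$ everywhere, so the left side of (b) is at most $C\sum_j2^j|U_j|^{k/d}$. Taking the infimum over the sets $U_j$ gives $C\|f\|_{L^{d/k,1}}$.

Conversely, assume (a) for $k=1$. Hölder's inequality on the cross-section of a tube gives
$$\|f_\delta^*\|_{L^{(d-1)p'}}\lesssim\delta^{1-d/p}\|f\|_p\qquad(1<p<d).$$
Since $(d-1)p'\ge p$, interpolation with the $L^\infty$ bound gives $\|f_\delta^*\|_d\lesssim\delta^{p/d-1}\|f\|_d$. Taking $p$ close to $d$ proves $\mathrm{Kak}(d)$. ∎

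**Proof of Theorem 3.** Write $p_0=p_{\gamma_0}$, where $0<\gamma_0<1$. Let $E\subset B(0,1)$ and $H=T_11_E$. Then $H\le2$, and $H$ vanishes for $|y|>1$.

Given $\theta<1$ close to 1, choose a triple for which the local estimate holds, with $q\ge\theta q_0$, $r\ge\theta r_0$ and $1/p\ge\theta/p_0$. Then
$$\|H\|_{[\gamma_0]}\lesssim\|H^\theta\|_{[\gamma_0]}=\|H\|^\theta_{L^{\theta q_0}(L^{\theta r_0})}\lesssim\|H\|_{L^q(L^r)}^\theta\lesssim|E|^{\theta^2/p_0}.$$
After rescaling, this gives $\|T_11_E\|_{[\gamma_0]}\lesssim R^{d(1-\theta^2)/p_0}$ for admissible $(E,R)$. So (18) holds.

Propositions 9(ii) and 11 give (19) for $\gamma_0<\gamma\le1$. We pass to functions as above, and use Christ's theorem for $\gamma\ge1$. ∎

**Proof of Corollary 2.** The two conditions are necessary, as one sees by testing on $\delta$-neighbourhoods of a point and of a $k$-disc. The first exception is shown by $|x|^{-k}/\log(1/|x|)$ on $|x|<1/2$. The second is shown by small neighbourhoods of a compact Besicovitch set of measure zero.

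For sufficiency there are three cases.

If $r\le p$, Hölder's inequality gives $\|T_kf(V,\cdot)\|_r\lesssim\|f\|_p$ uniformly in $V$.

If $p<r<\infty$, put $\theta=k^{-1}\big(d/p-(d-k)/r\big)\in(0,1]$. Then $(\theta p,\theta r)=(p_\gamma,r_\gamma)$ for some $\gamma>0$. Interpolate Theorem 1(a) with the local $L^\infty\to L^\infty(L^\infty)$ bound, using the mixed-norm Riesz–Thorin theorem. This gives (1) with $k/q+1/r=1/p$.

If $r=\infty$, $k\ge2$ and $d/k<p<\infty$, apply real interpolation between Theorem 1(b) and the local $L^\infty$ bound. This gives (1) with $q=kp$. ∎

## 8. Finite fields: proof of Theorem 4

Let $s=\#\mathbb F$. The case $k=1$ is the theorem of Ellenberg, Oberlin and Tao [EOT]. It states that for $u\ge0$ on $\mathbb F^n$,
$$\sum_{\ell}\Big(\max_x\sum_{x+\ell}u\Big)^n\le C_ns^{n-1}\sum u^n,\tag{22}$$
where $\ell$ runs over the one-dimensional subspaces.

Now let $k\ge2$, $p=d/k$ and $n=d-k+1$. Assume $f\ge0$ and $\sum f^p=1$. For an affine $j$-plane $L$, put
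$$f(L)=\sum_Lf,\qquad g(L)=\sum\prod_{i=0}^jf(x_i)^p,$$
where the second sum runs over affinely independent $(x_0,\dots,x_j)\in L^{j+1}$. Such a tuple determines $L$. So for each $j$,
$$\sum_{\dim L=j}g(L)\le1.\tag{23}$$

For each $V$, choose $P\parallel V$ maximizing $f(P)$, and put $m=m(V)=f(P)$. We must show that $\sum_Vm(V)^d\lesssim s^{k(d-k)}$.

Define the *type* of $V$ to be the least $j\in\{0,\dots,k\}$ for which some $j$-plane $L\subset P$ has $f(L)\ge2^{j-k}m$. Every proper affine subspace of $L$ then has mass less than $f(L)/2$. Choosing points one at a time, we see that for $0\le i\le j$,
$$\sum_{\substack{x_0,\dots,x_i\in L\\ \text{affinely independent}}}f(x_0)\cdots f(x_i)\gtrsim m^{i+1}.\tag{24}$$

**Type $j<k$.** By (24) and Hölder's inequality,
$$m^{(j+1)p}\lesssim s^{j(j+1)(p-1)}g(L),\qquad m^p\lesssim f(L)^p\le s^{j(p-1)}.$$
Multiply the first bound by the $(k-j-1)$-th power of the second. Since $k(p-1)=d-k$, this gives $m^d\lesssim s^{j(d-k)}g(L)$.

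The direction of a given $L$ lies in $O(s^{(k-j)(d-k)})$ subspaces $V$. By (23), the subspaces of type $j$ contribute $O(s^{k(d-k)})$.

**Type $k$.** Let $h=f^{(k-1)/k}$ on $P$. For a hyperplane $W\subset V$, put
$$a(W)=\max_{Q\subset P,\ Q\parallel W}h(Q).$$
We first show that
$$\sum_{W\subset V}a(W)^k\lesssim s^{k-1}\|h\|_{k'}^k=s^{k-1}m^{k-1}.\tag{25}$$

For affine hyperplanes $Q$ of $P$, put $\mathcal Rh(Q)=h(Q)-h(P)/s$. Then $\|\mathcal Rh\|_\infty\le\|h\|_1$. Each nonzero frequency annihilates exactly one $W$, so Plancherel's theorem gives
$$\sum_Q|\mathcal Rh(Q)|^2=s^{-1}\sum_{\xi\ne0}|\hat h(\xi)|^2\le s^{k-1}\|h\|_2^2.$$
Both bounds hold for all functions on $P$. The Riesz–Thorin theorem therefore gives $\sum_Q|\mathcal Rh(Q)|^k\le s^{k-1}\|h\|_{k'}^k$. Also $h(P)/s\le\|h\|_{k'}$, and there are $O(s^{k-1})$ choices of $W$. This proves (25).

Next, note that $f=(f^p)^{1/n}h^{(n-1)/n}$ on $P$. Apply (24) with $i=k-1$, and group the tuples by the hyperplane $Q$ they span. Hölder's inequality gives
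$$m^k\lesssim\sum_{W\subset V}a(W)^{k(n-1)/n}\sum_{Q\subset P,\ Q\parallel W}g(Q)^{1/n}.$$
Apply Hölder's inequality in $W$ and use (25). Since $kn-(k-1)(n-1)=d$, we obtain
$$m^d\lesssim s^{(k-1)(n-1)}\sum_{W\subset V}\Big(\sum_{Q\subset P,\ Q\parallel W}g(Q)^{1/n}\Big)^n.$$
The inner sum runs over a line in $\mathbb F^d/W\cong\mathbb F^n$ with direction $V/W$. Sum over $V$, and apply (22) for each fixed $W$. By (23), the total is at most
$$Cs^{(k-1)(n-1)}s^{n-1}\sum_Qg(Q)\le Cs^{k(d-k)}.\qquad∎$$

## References

[A] B. Awerbuch, *Complexity of network synchronization*, J. ACM 32 (1985).

[B] J. Bourgain, *Besicovitch type maximal operators and applications to Fourier analysis*, Geom. Funct. Anal. 1 (1991).

[C] M. Christ, *Estimates for the k-plane transform*, Indiana Univ. Math. J. 33 (1984). See also the exposition by S. Sato, arXiv:2010.03275.

[Co] A. Córdoba, *The Kakeya maximal function and the spherical summation multipliers*, Amer. J. Math. 99 (1977).

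[D1] S. W. Drury, *L^p estimates for the X-ray transform*, Illinois J. Math. 27 (1983).

[D2] S. W. Drury, *Generalizations of Riesz potentials and L^p estimates for certain k-plane transforms*, Illinois J. Math. 28 (1984).

[D3] S. W. Drury, *An endpoint estimate for certain k-plane transforms*, Canad. Math. Bull. 29 (1986).

[EOT] J. Ellenberg, R. Oberlin, T. Tao, *The Kakeya set and maximal conjectures for algebraic varieties over finite fields*, Mathematika 56 (2010).

[FT] H. Furstenberg, I. Tzkoni, *Spherical functions and integral geometry*, Israel J. Math. 10 (1971).

[L] D. R. Lewis, *Finite dimensional subspaces of L_p*, Studia Math. 63 (1978).

[LT] I. Łaba, T. Tao, *An x-ray transform estimate in R^n*, Rev. Mat. Iberoamericana 17 (2001).

[O1] R. Oberlin, *Bounds for Kakeya-type maximal operators associated with k-planes*, Math. Res. Lett. 14 (2007); arXiv:math/0512377.

[O2] R. Oberlin, *Two bounds for the X-ray transform*, Math. Z. 266 (2010); arXiv:math/0610942.

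[OA1] OpenAI, *The Kakeya maximal conjecture in three dimensions*, preprint, September 2026, github.com/openai/math.

[OA2] OpenAI, *Local smoothing for the Euclidean wave equation*, preprint, October 2026, github.com/openai/math.

[OS] D. M. Oberlin, E. M. Stein, *Mapping properties of the Radon transform*, Indiana Univ. Math. J. 31 (1982).

[SW] R. Schneider, W. Weil, *Stochastic and Integral Geometry*, Springer, 2008.

[T] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[Tr] H. Triebel, *Interpolation Theory, Function Spaces, Differential Operators*, North-Holland, 1978.

[W] T. Wolff, *A mixed norm estimate for the X-ray transform*, Rev. Mat. Iberoamericana 14 (1998).

[WZ] H. Wang, J. Zahl, *Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions*, arXiv:2502.17655.

[XW] X. Wang, *OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective*, arXiv:2611.30274.
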